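\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\TT}{\mathbb T}

\begin{document}

\title{The closure of $M\setminus L$ has Hausdorff dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1968 Freiman found elements of the Markov spectrum $M$ outside the Lagrange spectrum $L$. We prove that this happens wherever the Hausdorff dimension $d(t)$ of $L\cap(-\infty,t)$ increases: if $d(a)<d(b)$, then $(a,b)$ contains isolated points of $L$ and meets $M\setminus L$ in a set of dimension at least $d(b)/2$.

Consequently, the closure of $M\setminus L$ has Hausdorff dimension $1$, although $M\setminus L$ itself is known to have dimension less than $0.8$.
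\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}
The Lagrange spectrum $L$ records how well irrational numbers can be approximated by rationals, and the Markov spectrum $M$ records the minima of indefinite binary quadratic forms. They are closed sets with $L\subset M$; see the book \cite{CF} for their classical theory. Moreira \cite{Mo} proved that
$$d(t):=HD(L\cap(-\infty,t))=HD(M\cap(-\infty,t))$$
is a continuous function which vanishes exactly for $t\le3$. It first reaches the value $1$ at $t_1=3.334384\dots$ \cite{MMPV}.

The first elements of $M\setminus L$ were found by Freiman \cite{Fr} near $3.118$, and Matheus and Moreira \cite{MM1} described the part of $M$ lying in the corresponding gap of $L$. Other portions have been found since, and $0.594<HD(M\setminus L)<0.797$ by \cite{EJM,MMPV}. The geometric structure of $M\setminus L$ is one of the problems raised in \cite{Mo}, and little is known about where this set lies. It accumulates at $1+3/\sqrt2$ \cite{LMMV} and at $3$ \cite{ELMMV}. To our knowledge, these are the only points of $L\cap\overline{M\setminus L}$ found so far below $t_1$.

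We show that $M\setminus L$ is present wherever the spectra gain dimension.

\begin{theorem}\label{t.A}
If $d(a)<d(b)$, then $(a,b)$ contains infinitely many isolated points of $L$, and
$$HD((M\setminus L)\cap(a,b))\ge \tfrac12 d(b)=\tfrac12 HD(L\cap(a,b)).$$
\end{theorem}

This leads to a global picture below $t_1$. Put
$$h(t):=\frac{\log4}{\log(35/(t-3))}.$$

\begin{theorem}\label{t.B}
Let $3<t\le t_1$. Then $2h(t)<d(t)$, and:
\begin{itemize}
\item[(a)] $\frac12d(t)\le HD((M\setminus L)\cap(3,t))\le\frac12d(t)+h(t)$;
\item[(b)] outside a set of Hausdorff dimension at most $2h(t)$, every point of $L\cap(3,t)$ is a limit of points of $M\setminus L$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{c.C}
For every real $t$ one has $HD\big(L\cap\overline{M\setminus L}\cap(-\infty,t)\big)=d(t)$. In particular, $\overline{M\setminus L}$ has Hausdorff dimension $1$ and $M\setminus L$ has box dimension $1$.
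\end{corollary}

The factor $1/2$ in Theorem \ref{t.A} is optimal. Indeed, results of Erazo, Jeffreys and Moreira \cite{EJM} turn our inequality into an equality on their ``good intervals''.

\begin{corollary}\label{c.D}
Let $I\subset(3,t_1)$ be a good interval in the sense of \cite{EJM}, for instance $[3.05082,3.122183)$ or $[3.1299,3.285441)$. Every non-isolated point of $L$ in $I$ is a limit of points of $M\setminus L$. If $(a,b)\subset I$ contains such a point, then
$$HD((M\setminus L)\cap(a,b))=\tfrac12HD(L\cap(a,b)).$$
\end{corollary}

The closest earlier result is due to Erazo, Lima, Matheus, Moreira and Vieira \cite{ELMMV}. They proved that $HD((M\setminus L)\cap(3,t))\ge(\frac12-o(1))d(t)$ as $t\to3$, and asked whether this dimension equals $\frac12d(t)$ for all $t$ close to $3$. Theorem \ref{t.B}(a) gives the lower bound in their question on the whole range $(3,t_1]$. We do not prove the matching upper bound in general. Near $3$, an upper bound with an error of the same order as $h(t)$ was announced by Moreira and Villamil (see \cite[\S1.2]{ELMMV}).

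\subsection{Comments on the proof}
We use the mechanism of Freiman and Flahive \cite{Fr,Fl}, in the form given in \cite{MM2,LMMV}. One looks for a sequence $W$ of odd period with two properties. A Markov value close to that of $W$ should force a long subword of $W$ (\emph{local uniqueness}), and this subword should force the entire left half of $W$ (\emph{self-replication}). Local uniqueness is the main difficulty. It has been obtained by case analysis for specific words and, in \cite{ELMMV}, by a counting argument which relies on the special combinatorics near $3$ and on linear forms in logarithms.

We obtain it without knowing the forbidden words. An endpoint of a gap of a sum of Cantor sets has finitely many representations, and the nonlinearity of M\"obius maps allows us to break the ties among them. We then make the ratio between the scales on the two sides of the sequence generic, after which any words can be inserted. Two mirror images of the central word produce self-replication to the left but not to the right.

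The use of relative scales comes from Moreira--Yoccoz \cite{MY}, and the selection of good pairs of words in Proposition \ref{p.seed} is in the spirit of Peres--Shmerkin \cite{PS}. Section \ref{s.components} develops an idea of \cite{MM2}, also used in \cite{MV,EJM}: between two admissible continuations of a sequence one looks for a third, simpler one.

\subsection{Organization of the article}
Section \ref{s.prelim} contains preliminaries. In Section \ref{s.top} we state two results about subshifts of finite type, Theorems \ref{t.small} and \ref{t.top}, and deduce the statements above. Theorem \ref{t.small} is proved in Section \ref{s.components}. Sections \ref{s.blocks}, \ref{s.corners} and \ref{s.seeds} produce sequences which are determined by their Markov values. Section \ref{s.proof} closes them up into periodic sequences and proves Theorem \ref{t.top}.

\section{Some preliminaries}\label{s.prelim}

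\subsection{Continued fractions}
Since $t_1<\sqrt{12}$, we only need words in the digits $1$ and $2$. We write $|u|$ for the length of $u$ and $u^T$ for its transpose. A bar denotes periodic repetition and a subscript denotes multiplicity, so that $1_32_2=11122$. Let $\varphi=(1+\sqrt5)/2$ and $\Gamma=PGL_2(\mathbb Z)$, and let $g_u\in\Gamma$ be the map with $g_u([0;\alpha])=[0;u\alpha]$.

One always has $0.366<[0;\alpha]<0.733$. If $u$ is the longest common prefix of $\alpha\ne\beta$, then $|[0;\alpha]-[0;\beta]|\asymp|g_u'|$, where the derivative is taken anywhere on $[0,1]$. The sign of the difference is determined by the parity of $|u|$ and the next digit. If $u$ has $n_1$ ones and $n_2$ twos, then
\begin{equation}\label{e.size}
\varphi^{-2n_1}(1+\sqrt2)^{-2n_2}\lesssim|g_u'|\lesssim\varphi^{-2|u|}.
\end{equation}

\subsection{Markov values}
For $A=(a_n)_{n\in\mathbb Z}$ let $A_+=a_1a_2\dots$ and $A_-=a_{-1}a_{-2}\dots$, and put
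$$\lambda_i(A)=[a_i;a_{i+1},\dots]+[0;a_{i-1},a_{i-2},\dots],\qquad m(A)=\sup_i\lambda_i(A).$$
We call $A$ \emph{centered} if $m(A)=\lambda_0(A)$. Every element of $M$ is the Markov value of a centered sequence, and $L$ is the closure of the set of Markov values of periodic sequences \cite[Chapters 1 and 3]{CF}.

From $[0;2,\alpha]+[0;1,1,\alpha]=1$ and $|[0;1_n,2,\dots]-1/\varphi|\le0.3\varphi^{-2n}$ one gets
\begin{equation}\label{e.sparse}
m(A)\le3+0.35\varphi^{-2k}
\end{equation}
whenever the twos of $A$ come in pairs $2_2$ separated by at least $k\ge2$ ones.

For irrational $x\neq y$ and a reduced fraction $r=p/q\in\mathbb Q\cup\{\infty\}$, put
$$\mu_r(y,x)=\frac{|x-y|}{|qx-p|\,|qy-p|},\qquad m(y,x)=\sup_r\mu_r(y,x).$$
These quantities are invariant under the simultaneous action of $\Gamma$ on $x,y,r$. By reduction theory, a pair with $m(y,x)\le\sqrt{12}$ is $\Gamma$-equivalent to some $(-[0;A_-],a_0+[0;A_+])$, and then $m(y,x)=m(A)$.

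\subsection{Subshifts and Gauss-Cantor sets}
For a finite prefix-free set $\mathcal B$ of words, $K(\mathcal B)$ is the set of numbers $[0;b_1b_2\dots]$ with $b_i\in\mathcal B$. Let
$$\Sigma_t=\{A:m(A)\le t\},\qquad K_t=\{[0;A_+]:A\in\Sigma_t\}.$$
We use two results of Moreira, both stated in \cite{Mo}.
\begin{itemize}
\item The Hausdorff and box dimensions of $K_t$ have a common value $D(t)$, and $d(t)=\min\{1,2D(t)\}$. In particular, $M$ is nowhere dense in $(3,t_1)$.
\item If $K,K'$ are images of sets $K(\mathcal B),K(\mathcal B')$ under M\"obius maps, then $HD(K+K')=\min\{1,HD(K)+HD(K')\}$.
\end{itemize}

Let $T\in(3,t_1)\setminus M$. Then $\Sigma_T=\Sigma_{T-\delta}$ for some $\delta>0$, so $\Sigma_T$ is a subshift of finite type. Its \emph{components} are its finitely many maximal transitive subshifts. We write $H\to H'$ if some sequence of $\Sigma_T$ has its left end in $H$ and its right end in $H'$. This is a partial order, and a sequence with both ends in $H$ belongs to $H$.

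Put $\dim H=HD\{[0;A_+]:A\in H\}$. The following facts are standard (cf.\ \cite[Chapter 4]{PT}). This dimension is also the box dimension, and it does not change if the left half of $A$ is prescribed. One has $\dim H^T=\dim H$ and $D(T)=\max_H\dim H$. A proper subshift of $H$ has smaller dimension.

\section{$M\setminus L$ near the top of the main component}\label{s.top}

For $T\in(3,t_1)\setminus M$, let $X_T$ be the component of $\Sigma_T$ containing $\overline1$. It is invariant under transposition. Let $z_T=\max_{X_T}\lambda_0$.

\begin{theorem}\label{t.small}
One has $h(t)<D(t)$ for $3<t\le t_1$. Every component of $\Sigma_T$ other than $X_T$ has dimension at most $h(T)$.
\end{theorem}

It follows that $\dim X_T=D(T)$, that $z_T>3$, and that
\begin{equation}\label{e.other}
HD(\lambda_0(\Sigma_T\setminus X_T))\le D(T)+h(T)<2D(T).
\end{equation}

\begin{theorem}\label{t.top}
For every $\vartheta>0$, the interval $(z_T-\vartheta,z_T+\vartheta)$ contains an isolated point of $L$ and a subset of $M\setminus L$ of dimension greater than $D(T)-\vartheta$.
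\end{theorem}

These two theorems imply our main results.

\begin{proof}[Proof of Theorem \ref{t.A}]
We may assume $3\le a<b\le t_1$. For $T\in(a,b)\setminus M$ close to $b$ we have $\dim X_T=D(T)>D(a)$, so $a<z_T<b$. Apply Theorem \ref{t.top}, and let $\vartheta\to0$ and $T\to b$. Since $d$ is continuous, $(a,b)$ contains infinitely many disjoint intervals on which $d$ increases, hence infinitely many isolated points of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
The lower bound in (a) follows from Theorem \ref{t.A}. Let $z\in(M\setminus L)\cap(3,t)$ be the value of a centered sequence $A$. Take a rational $T\in(z,t)\setminus M$ with $[z,T]\cap L=\emptyset$. If $A\in X_T$, approximating $A$ by periodic points of $X_T$ gives an element of $L$ in $[z,T]$. Hence $z\in\lambda_0(\Sigma_T\setminus X_T)$, and \eqref{e.other} gives the upper bound.

Now let $z\in L\cap(3,t)$ lie outside $\overline{M\setminus L}$. By Theorem \ref{t.A} there are rationals $S<z<T$ in $(3,t)\setminus M$ with $D(S)=D(T)$. Then $X_S\subset X_T$ have the same dimension, so they are equal. Periodic sequences with Markov value near $z$ therefore lie in other components of $\Sigma_T$. So $z\in\lambda_0(H)$ for one of these components, and $HD(\lambda_0(H))\le2h(t)$.
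\end{proof}

Corollary \ref{c.C} follows from Theorem \ref{t.B}(b). For Corollary \ref{c.D} we use two facts from \cite[\S\S1.3, 1.5]{EJM}, valid on good intervals. First, $D$ is not constant near any non-isolated point of $L$. Second, $M\setminus L$ has local dimension $D(z)$ at each of its non-isolated points $z$. The first allows us to apply Theorem \ref{t.A}, and the second gives the upper bound.

For the rest of the paper $T$ is fixed, and we write $\Sigma,X,D$ for $\Sigma_T,X_T,D(T)$. Thus $D<1/2$. We fix $N\ge4$ such that $\Sigma$ is defined by forbidden words of length at most $N$.

\section{The other components are small}\label{s.components}

Put $\varepsilon=T-3<0.335$. We say that $x$ is a \emph{continuation} of $y$ if $m(y,x)\le T$. We use two elementary bounds, the first of which is seen by sending $r$ to $\infty$.
\begin{itemize}
\item[(I)] If $x$ lies on the arc of $\mathbb R\cup\{\infty\}$ with endpoints $x_1,x_2$ that avoids $r$, then $\mu_r(y,x)\le\max_i\mu_r(y,x_i)$.
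\item[(II)] If $y<x$ and $r\in\mathbb Q\setminus[y,x]$, then $\mu_r(y,x)\le1/\dist(r,[y,x])$.
\end{itemize}

We also use Markov's theory in the following form (see \cite[\S\S2.7, 4.8]{Sp} and \cite[Chapter 2]{CF}). The \emph{Markov fractions} $p/q$ form a set of rationals which contains $0$ and is invariant under integer translations. Let $m_q=\sqrt{9-4/q^2}$, and call the open interval $(a,b)$ with center $p/q$ and length $3-m_q$ a \emph{Markov interval}. These intervals are pairwise disjoint, they cover $\mathbb Q$, and their endpoints are accumulation points of Markov fractions. The numbers $b$ and $a+3$ are the roots of a Markov form. Thus $m(b,a+3)=m_q$, and they are the fixed points of an element $\gamma\in SL_2(\mathbb Z)$ of trace $3q$. Its multiplier $\Lambda\ge\varphi^4$ satisfies $m_q=3(\Lambda-1)/(\Lambda+1)$.

Let $\mathcal E$ be the set of endpoints of Markov intervals. Since $m$ is lower semicontinuous, $m(x,x\pm3)\le3$ for $x\in\mathcal E$. Together with (I), this gives:
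\begin{itemize}
\item[(III)] If $x\in\mathcal E$, $|x-y|\ge3$ and $|r-x|<3$, then $\mu_r(y,x)\le3$.
\end{itemize}

If $x$ has a continuation, let $[x]$ be the component in which its continued fraction ends. It depends only on the $\Gamma$-orbit of $x$, and $m(y,x)\le T$ implies $[y]^T\to[x]$.

\begin{lemma}\label{l.ends}
One has $[x]=X$ for all $x\in\mathcal E$.
\end{lemma}

\begin{proof}
Let $(a,b)$ be a Markov interval. The pair $(b,a+3)$ corresponds to a periodic sequence, so $[b]^T=[a]$. The pairs $(b,b+3)$ and $(a,a+3)$ give $[a]\to[b]\to[a]$. Hence $[a]=[b]=[a]^T$.

If $x<x'\le x+\varepsilon$ are in $\mathcal E$, then $m(x,x'+3)\le T$: use (III) for $r\in(x-3,x'+6)$ and (II) for the other finite $r$. So $[x]=[x']$. Since the Markov intervals have dense union, $[x]$ is constant on $\mathcal E$. Finally, $\varphi^{-2}=[0;2,\overline1]$ belongs to $\mathcal E$.
\end{proof}

Call $y$ \emph{trapped} if $[y]^T\not\to X$. A trapped number has no continuation in $\mathcal E$.

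\begin{lemma}\label{l.exit}
Let $y$ be trapped, with continuations $\alpha\le y-1/3$ and $\beta\ge y+1$.
\begin{itemize}
\item[(a)] There is no $x\in\mathcal E$ with $\max\{\beta,y+3\}\le x\le y+T$.
\item[(b)] If $\alpha\le y-1$ and $\beta<y+T$, then $[\beta,y+T]$ lies in a Markov interval.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Such an $x$ would be a continuation of $y$. Indeed, $\mu_\infty(y,x)\le T$. We use (I) for $r\in(\alpha,\beta)$, (III) for $r$ in the overlapping interval $(x-3,x+3)$, and (II) for the remaining $r$.

(b) By (a) we may assume that $\beta<y+3$ and that $[y+3,y+T]$ lies in a Markov interval $(a+3,b+3)$. Then $y\in(a,b)\subset(\alpha,\beta)$. Suppose $\beta\le a+3$. For $r\in(a,b)$, (I) gives $\mu_r(y,a+3)\le T$. For the other $r$, (I) gives $\mu_r(y,a+3)\le\max\{m(a,a+3),m(b,a+3)\}\le3$. So $a+3$ is a continuation of $y$, a contradiction.
\end{proof}

\begin{lemma}\label{l.two}
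Let $y$ be trapped, with a continuation $\alpha\le y-1$. The numbers $1/(\beta-y)$, where $\beta\ge y+1$ is a continuation of $y$, are covered by two intervals of length $\ell=2\varepsilon/(35T)$.
\end{lemma}

\begin{proof}
We may assume that there are at least two such $\beta$. By Lemma \ref{l.exit}(b) they all lie in one Markov interval $(a+3,b+3)$, and $y<b$. It suffices to cover their images under $w(x)=1/(x-b)$. These lie in $(1/3,1/m_q)$, which has length $2/(3(\Lambda-1))$. So we may assume that this length exceeds $2\ell$, that is,
\begin{equation}\label{e.Lambda}
(\Lambda-1)\varepsilon/(3T)<35/18.
\end{equation}

Take $\gamma$ repelling at $a+3$. It acts by $w\mapsto\Lambda w-(\Lambda+1)/3$. The numbers $u_i=b-\gamma^iy$, $i\ge0$, are positive and satisfy $u_i>\Lambda u_{i+1}$. Put $w_i=w(\gamma^i\beta)$, and let the \emph{index} of $\beta$ be the last $i$ with $w_i>0$. For this $i$, the bound $\mu_\infty\le T$ gives
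$$w_i\ge\frac1{T-u_i},\qquad -w_{i+1}\ge\frac1{T+u_{i+1}},\qquad\text{while}\qquad\Lambda w_i-w_{i+1}=\frac{\Lambda+1}3.$$
By convexity of $1/x$ we get $\Lambda u_i-u_{i+1}\le(\Lambda+1)\varepsilon$. Therefore
\begin{equation}\label{e.cluster}
u_{i+1}<\frac{\varepsilon}{\Lambda-1}\qquad\text{and}\qquad-\frac{\varepsilon}{3T}\le w_i-\frac13\le\frac{\varepsilon}{3T(\Lambda-1)}.
\end{equation}
So the values $w_0$ of the continuations of a given index lie in an interval of length $\varepsilon/(3T(\Lambda-1))\le\ell$. For $i=0$ this uses $w_0>1/3$, and for $i\ge1$ it uses the expansion by $\Lambda^i$.

It remains to show that at most two indices occur. Suppose that $\beta$ has index $i$ and $\tilde\beta$ has index at least $i+2$. The trapped number $y'=\gamma^{i+1}y$ has the continuations $\alpha'=\gamma^{i+1}\beta$ and $\beta'=\gamma^{i+1}\tilde\beta\in(a+3,b+3)$. By \eqref{e.Lambda} and \eqref{e.cluster},
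$$0<-w_{i+1}\le\frac13+\frac{\Lambda\varepsilon}{3T}<2.32\qquad\text{and}\qquad u_{i+1}<\min\{\varepsilon,0.06\}.$$
Hence $y'-\alpha'>0.43-0.06>1/3$, and $x=b+3$ contradicts Lemma \ref{l.exit}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.small}]
Let $H\ne X$. After transposing, we may assume $H\not\to X$. Fix the left half $A_-$ of a sequence of $H$. Then $y=-[0;A_-]$ is trapped. Let $F$ be any set of at least two numbers $[a_0;a_1,\dots]$ which extend this left half in $H$.

Shift to the first digit at which the elements of $F$ differ, and then apply $x\mapsto1/(x-2)$. This element of $\Gamma$ sends $y$ into $(-0.43,-0.36)$. It sends $F$ into $(-\infty,-1.57)\cup(1.36,\infty)$, and the image meets both half-lines. In the coordinate $1/(x-y)$, the set $F$ now has diameter at least $2/T$. By Lemma \ref{l.two} and its mirror image, it is covered by four intervals of length $\ell$. M\"obius maps act affinely on this coordinate. So, in the original coordinate $1/(x-y)$, every such $F$ is a union of four sets of diameter at most $(\varepsilon/35)\operatorname{diam}F$. Iterating, we get $\dim H\le h(T)$.

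Now let $t=3+\varepsilon\le t_1$ be arbitrary. By \eqref{e.size}, $D(t)>s$ if some prefix-free family of words has all its concatenations in $\Sigma_t$ and satisfies $\sum(\varphi^{-2n_1}(1+\sqrt2)^{-2n_2})^s>1$.

If $\varepsilon\le0.14$, let $k\ge2$ be maximal with $\varphi^{-2k}\ge\varepsilon$. The family $\{1_n2_2:n\ge k\}$ is admissible by \eqref{e.sparse}. For $s=h(t)<0.26$ its sum is at least $(\varepsilon/34)^s/(1-\varphi^{-2s})$, which exceeds $1$ because $(\varepsilon/35)^s=1/4$ and $\varphi^{-2s}>3/4$.

If $\varepsilon\ge0.14$, take $\{1_{n-1}2_k1:n,k\ge2\}$. Its concatenations have Markov value less than $3.06$, and its sum at $s=0.3>h(t)$ exceeds $1.8$.
\end{proof}

\section{Inserting words between long runs of ones}\label{s.blocks}

\subsection{Blocks and phases}
Let $\omega=[0;\overline1]=1/\varphi$ and $\nu=g_1'(\omega)=-\varphi^{-2}$. The map $\chi(x)=\sqrt5(x-\omega)/(x+\varphi)$ satisfies $\chi g_1=\nu\chi$ and $\chi'(\omega)=1$. We give the circle $\TT=\mathbb R^*/\nu^{\mathbb Z}$ its logarithmic metric.

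A \emph{block} is a word $b$ with $\overline1\,b\,\overline1\in X$. It is \emph{$r$-padded} if it begins and ends with $1_r$. Concatenations of $N$-padded blocks lie in $X$. Put $\tau(b)=(\chi g_b\chi^{-1})'(0)$. This is an element of $\mathbb Q(\sqrt5)$ of logarithmic height $O(|b|)$. We have $\tau(1b)=\tau(b1)=\nu\tau(b)$, and $\tau(b^T)=\tau(b)$ because the matrices of $g_1$ and $g_2$ are symmetric. If $u$ ends with $1_r$, the pole of $g_u\chi^{-1}$ has modulus $\gtrsim\varphi^{2r}$, so
\begin{equation}\label{e.mult}
g_{ub}'(\omega)=g_u'(\omega)\,\tau(b)\,(1+O(\varphi^{-2r})).
\end{equation}
Put $s(u,u')=g_u'(\omega)/g_{u'}'(\omega)$. If $A_+=u\overline1$ and $A_-=u'\overline1$, the class of $s(u,u')$ in $\TT$ is the \emph{phase} of $A$.

Let $\mathcal H=\{\nu^n\chi([0;\beta]):\overline1\beta\in\Sigma,\ n\in\mathbb Z\}$. For a block $b$, let $\Delta(b)$ be the closure in $\TT$ of the set of nonzero elements of $\mathcal H-\chi([0;b\overline1])$. It contains $\Delta(1)$ and is not affected by padding $b$.

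Fix $D'\in(D,1/2)$. Then $\Delta(b)$ is covered by $O(|b|\rho^{-D'})$ arcs of length $\rho$. Indeed, the sequences which first leave $\overline1\,b\,\overline1$ at a given position contribute a uniformly Lipschitz image of a subset of $K_T$. Positions farther from $b$ than a constant times $\log(1/\rho)$ contribute only points within $\rho$ of $\Delta(1)\cup\tau(b)\Delta(1)$. Hence the compact set
$$E(b,b')=\{-x'/x:x\in\Delta(b),\ x'\in\Delta(b')\}$$
satisfies
\begin{equation}\label{e.E}
\operatorname{Leb}\{s\in\TT:\dist(s,E(b,b'))\le\rho\}=O(|b|\,|b'|\,\rho^{1-2D'}).
\end{equation}
Away from this set of phases, changes on the two sides of a sequence cannot cancel:

\begin{lemma}\label{l.sep}
There is a constant $c_0$ with the following property. Let $r\ge c_0$ and $c_0\varphi^{-r}\le\rho\le1$. Let $\alpha=b_0b_1\dots$ and $\alpha'=b_0'b_1'\dots$, where $b_0,b_0'$ end with $1_r$ and the other words are $r$-padded blocks. Put $s_k=s(b_0\dots b_{k-1},b_0'\dots b_{k-1}')$, let $k_0\le\infty$, and suppose that
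$$\big|\log|s_k|\big|,\ \big|\log|s_{k+1}|\big|\le r/10\quad\text{and}\quad\dist(s_k,E(b_k,b_k'))\ge\rho\qquad(1\le k\le k_0).$$
Let $B\in\Sigma$ be such that $B_+,B_-$ begin with $b_0,b_0'$, and put $\delta=[0;B_+]-[0;\alpha]$ and $\delta'=[0;B_-]-[0;\alpha']$. Then either $B_+,B_-$ begin with $b_0\dots b_{k_0}$, $b_0'\dots b_{k_0}'$, or
$$|\delta+\delta'|\ge c_0^{-1}\rho\max\{|\delta|,|\delta'|\}.$$
\end{lemma}

\begin{proof}
By symmetry, suppose that $B_+$ leaves $\alpha$ inside $b_k$, with $k\le k_0$. We may assume $1/2\le|\delta'/\delta|\le2$. By the bounds on $s_k$ and $s_{k+1}$, the word $B_-$ leaves $\alpha'$ inside $b_k'$ or within $r/2$ digits of it.

Let $u'=b_0'\dots b_{k-1}'$. Replacing $\alpha'$ by $u'b_k'\overline1$ changes $\delta'$ by a factor $1+O(\varphi^{-r})$. The point $\chi g_{u'}^{-1}([0;B_-])$ lies in $\mathcal H$, since $r/2\ge N$, and has modulus $O(\varphi^r)$. On this range the derivative of $g_{u'}\chi^{-1}$ is $g_{u'}'(\omega)(1+O(\varphi^{-r}))$. So $\delta'/g_{u'}'(\omega)$ is within $O(\varphi^{-r})$ of $\Delta(b_k')$. The same argument applies to $\delta$. Thus $-\delta'/\delta$ is within $O(\varphi^{-r})$ of $s_k^{-1}E(b_k,b_k')$ in $\TT$, and so at distance at least $\rho/2$ from $1$.
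\end{proof}

\subsection{Adjusting the phase}
Fix a large $n_0\ge N$ with $t_0:=3+0.35\varphi^{-2n_0}<z_T$. A block is \emph{sparse} if it is a concatenation of the words $1$ and $1_{n_0}2_21_{n_0}$. By \eqref{e.sparse}, concatenations of sparse blocks have Markov value at most $t_0$.

\begin{lemma}\label{l.tune}
For all large $R$ and all $s\in\TT$ there is a sparse block $e$ with $|e|=O(R^2)$ and $\dist(\tau(e),s)=O(\varphi^{-2R})$.
\end{lemma}

\begin{proof}
We have $\tau(2_21_n2_2)=\nu^n\tau(2_2)^2(1+c\nu^n)^{-2}$, where $c\ne0$ because $g_{22}$ fixes neither fixed point of $g_1$. For even $n\ge2n_0$, the numbers $\delta_n=-2\log(1+c\nu^n)$ have constant sign and $|\delta_n|\asymp\varphi^{-2n}$. Let $k$ be a large constant. By the greedy algorithm, the sums $\sum k_n\delta_n$ over even $n\in[2n_0,R]$, with integers $0\le k_n\le k$, are $O(\varphi^{-2R})$-dense in an interval longer than $\TT$.

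For each such $n$ take $k_n$ copies of $2_21_n2_2$ and $k-k_n$ copies of $2_21_{2R}2_2$, and put runs $1_{2R}$ between and around them. By \eqref{e.mult}, the resulting block has $\tau=s_R\exp(\sum k_n\delta_n+O(R\varphi^{-4R}))$ in $\TT$, where $s_R$ does not depend on the $k_n$.
\end{proof}

A \emph{move} is a pair of blocks $(b,b')$. It leads from the phase $s$ to $s'=s\tau(b)/\tau(b')$, and its \emph{reversal} $(b'^T,b^T)$ leads back from $s'$ to $s$. The move is \emph{allowed} at $s$ if
$$s\notin E(b,b')\qquad\text{and}\qquad s'\notin E(b'^T,b^T).$$
By \eqref{e.E}, any given finite sequence of moves is allowed at an open dense set of initial phases. We call $(b,1)$ the \emph{right move} $b$, and $(1,b)$ the \emph{left move} $b$. A \emph{palindromic list} is a nonempty list $e_1,\dots,e_k,e_k^T,\dots,e_1^T$ of sparse blocks, each containing a $2$.

\begin{lemma}\label{l.J}
There is an open dense set $\mathcal J\subset\TT$ such that, for $s\in\mathcal J$, the phases reached from $s$ by allowed palindromic lists of right moves are dense in a neighborhood of $s$. The same holds for left moves.
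\end{lemma}

\begin{proof}
Let $R$ be large and $\rho=\varphi^{-R}$. By Lemma \ref{l.tune}, there are sparse blocks $e_\pm$ of length $O(R^2)$ with $\tau(e_\pm)=\exp(t_\pm)$ in $\TT$, where $t_+=\rho+O(\rho^2)$ and $t_-=-\sqrt2\rho+O(\rho^2)$.

The ratio $t_-/t_+$ is irrational. Indeed, suppose it equals $p/q$ in lowest terms. Then $\exp(t_+)$ is the $q$th power of a positive element $\ne1$ of $\mathbb Q(\sqrt5)$. The heights of such elements are bounded below, so $q=O(R^2)$. This contradicts $|p/q+\sqrt2|=O(\rho)$.

Let $\mathcal J_R$ be the open set of $s$ such that the right and left moves $e_\pm,e_\pm^T$ are allowed at all phases at distance at most $5\rho$ from $s$. By \eqref{e.E}, the measure of its complement tends to $0$. Put $x_0=0$. Given $x_{i-1}$, let $(e_i,x_i)=(e_+,x_{i-1}+t_+)$ if $x_{i-1}\le0$, and $(e_i,x_i)=(e_-,x_{i-1}+t_-)$ otherwise. This is an irrational rotation of $(t_-,t_+]$, so the $x_k$ are dense in that interval. Starting from $s\in\mathcal J_R$, the list $e_1,\dots,e_k,e_k^T,\dots,e_1^T$ keeps the phase within $5\rho$ of $s$ and leads to $s\exp(\pm2x_k)$, the sign depending on the side. We take $\mathcal J=\bigcup_R\mathcal J_R$.
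\end{proof}

\section{Representations of endpoints of gaps}\label{s.corners}

\subsection{Systems and cones}
Let $K=\{[0;A_+]:A\in X\}$. A \emph{piece} is a set $f(K')$, where $K'\subset K$ is a cylinder and $f$ is a real M\"obius map with no pole on the convex hull of $K'$. The coset $f\Gamma$ is the \emph{chart} of the piece. A \emph{system} $\cZ$ is a finite disjoint union of products of two pieces. We denote by $S(\cZ)$ the set of sums $x+y$ of its points, and call $(x,y)$ a \emph{representation} of $x+y$.

By Moreira's formula, every nonempty relatively open subset of $S(\cZ)$ has dimension $2D<1$. So closed subsets of smaller dimension are nowhere dense in $S(\cZ)$. We call them \emph{negligible}.

A \emph{local minimum} of a subset of $\mathbb R$ is a point isolated from the left. Local minima are dense in $S(\cZ)$. A \emph{corner} is a point of $\cZ$ whose coordinates are local minima of their pieces. If $(z-\delta,z)$ misses $S(\cZ)$, both coordinates of any representation of $z$ have a gap of length $\delta$ on their left. So a local minimum of $S(\cZ)$ has finitely many representations, and they are corners.

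A point $(x,y)\in\cZ$ is \emph{stable} if it is the only representation of its sum and, for some $c>0$,
$$|x'+y'-x-y|\ge c(|x'-x|+|y'-y|)$$
on the product containing it. Stability persists when the pieces are moved by maps $C^1$-close to the identity. A corner which is the only representation of its sum is stable, and this sum is a local minimum.

Let $x$ be a local minimum of a piece $f(K')$. From some point on, each digit of $f^{-1}(x)$ is the extremal choice, which depends only on the previous $N$ digits and on the parity of the position. So $f^{-1}(x)$ is eventually periodic, with a period taken from a finite list. Hence there is a hyperbolic $\psi\in\Gamma$ such that $f\psi f^{-1}$ fixes $x$, preserves the germ of the piece at $x$, and has derivative in $(0,1)$ there. We call this derivative the \emph{multiplier} of $x$. Let $x^*$ be the other fixed point, so that $f^{-1}(x^*)$ is the Galois conjugate of $f^{-1}(x)$. Put
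$$\kappa(x)=\frac1{x^*-x},\qquad\Phi_x(\xi)=x+\frac{\xi}{1+\kappa(x)\xi}.$$
Near $x$, the piece is the image under $\Phi_x$ of a unique closed set $C(x)\subset[0,\infty)$ invariant under the multiplier. This is the \emph{cone} at $x$. Away from $0$ it is locally a piece, with chart $\Phi_x^{-1}f\Gamma$. An increasing M\"obius map multiplies the cone by its derivative at $x$. Up to dilation, there are finitely many cones with their charts.

Addition is proper on products of cones, and we use the vocabulary above for finite unions of such products too. Near a sum whose representations have positive coordinates, such a union can be replaced by a system.

Let $z$ be a local minimum of $S(\cZ)$, with representations $(x_j,y_j)$. Its \emph{tangent system} is $\cZ_z=\bigsqcup_jC(x_j)\times C(y_j)$. By simultaneous approximation, there are $\epsilon_n\to0$ and powers $\epsilon_{n,j},\epsilon_{n,j}'$ of the multipliers of $x_j,y_j$, all asymptotic to $\epsilon_n$. For $P=(\xi,\eta)$ in the $j$th product, put
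$$P_n=\big(\Phi_{x_j}(\epsilon_{n,j}\xi),\ \Phi_{y_j}(\epsilon_{n,j}'\eta)\big),$$
which belongs to $\cZ$ for large $n$. Since cones lie in $[0,\infty)$, compactness gives the following.
\begin{itemize}
\item[(Z)] Every point of $\cZ$ with sum $z+O(\epsilon_n)$ has the form $P_n$ with $P$ bounded. After translation and division by $\epsilon_n$, the maps $P\mapsto P_n$ tend to the identity in $C^1$ on bounded sets. In particular, if $P$ is stable, then so is $P_n$ for large $n$.
\end{itemize}

\subsection{Two arithmetic lemmas}

\begin{lemma}\label{l.laurent}
Let $v_n\in(0,\infty)^k$ lie in a finitely generated multiplicative group. Suppose that $v_n\to0$ and that all ratios of coordinates of $v_n$ tend to $1$. If a polynomial $F$ vanishes at infinitely many $v_n$, then along a subsequence $F(uv_n)=0$ for all $u$. In particular, $F(u,\dots,u)=0$ for all $u$.
\end{lemma}

\begin{proof}
By Laurent's theorem \cite{La}, the zeros of $F$ in a finitely generated subgroup of $(\mathbb C^*)^k$ lie in finitely many cosets of algebraic subgroups on which $F$ vanishes identically. So a subsequence lies in one coset of such a subgroup $G$. A monomial which is trivial on $G$ is constant along this subsequence, and so has total degree $0$. Hence $G$ contains the diagonal.
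\end{proof}

\begin{lemma}\label{l.hecke}
If $g\in PGL_2(\mathbb Q)\setminus\Gamma$, then $HD(\Gamma K\cap g^{-1}\Gamma K)<D$.
\end{lemma}

\begin{proof}
Represent $g$ by a primitive integer matrix of determinant $\pm k$, where $k\ge2$. It suffices to bound $HD(K\cap g^{-1}\Gamma K)$ away from $D$ in terms of $k$. By the Smith normal form, the matrix kills a point $\pi\in\mathbb P^1(\mathbb Z/k\mathbb Z)$. Call a convergent $p/q$ of $x\in K$ \emph{special} if it reduces to $\pi$ and ends in the middle of a subword $1_{2N}$. Then $q^2|x-p/q|<1/2$, and the reduced fraction $p'/q'=g(p/q)$ satisfies
$$q'^2|gx-p'/q'|=(1+o(1))\,q^2|x-p/q|/k.$$
If $x$ has infinitely many special convergents, the Lagrange value of $gx$ is therefore at least $2k>\sqrt{12}$, and $gx\notin\Gamma K$.

The matrices of $1_2$ and $2_2$ generate the commutator subgroup of $PSL_2(\mathbb Z)$, which is transitive on $\mathbb P^1(\mathbb Q)$ \cite{Co}. So the semigroup generated by the matrices of $1$ and $1_N2_21_N$, which is a group modulo $k$, is transitive on $\mathbb P^1(\mathbb Z/k\mathbb Z)$. Thus every cylinder of $K$ has a subcylinder, a bounded number of digits deeper, whose points have a new special convergent. Avoiding these removes a definite proportion of the $D$-dimensional measure of each cylinder at each step. Hence the points with finitely many special convergents have dimension at most $D-c(k)$, with $c(k)>0$.
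\end{proof}

\subsection{Breaking ties}
Let $z$ be a local minimum of $S(\cZ)$ such that all the numbers $\kappa_j=\kappa(x_j)$ and $\kappa_j'=\kappa(y_j)$ are nonzero. A local minimum $\zeta$ of $S(\cZ_z)$ is \emph{generic} if each of its representations $(\xi,\eta)$, say in the $j$th product, satisfies
$$\xi,\eta,\xi^*,\eta^*\in(0,\infty)\qquad\text{and}\qquad\kappa_j\xi\ne\kappa_j'\eta.$$
The non-generic local minima lie in a negligible set. Indeed, the last condition excludes a line. Also, a bounded interval contains only finitely many quadratic irrationals of given discriminant which are at a definite distance from their conjugates. So the local minima $\xi$ of a cone with $\xi^*\notin(0,\infty)$ are discrete in $(0,\infty)$.

\begin{lemma}\label{l.ties}
Let $\zeta$ be generic, and let $z_n$ be the smallest of the sums of the points $P_n$, where $P$ represents $\zeta$. For infinitely many $n$, the number $z_n$ is a local minimum of $S(\cZ)$, its representations are among these $P_n$, and the following hold after exchanging the two coordinates in some of them.
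\begin{itemize}
\item[(a)] The data $\xi,\eta,\kappa_j,\kappa_j',\epsilon_{n,j},\epsilon_{n,j}'$ are the same for all representations of $z_n$.
\item[(b)] If $(x,y)$ and $(\tilde x,\tilde y)$ represent $z_n$, then $\kappa(x)$ and $\kappa(\tilde y)$ are nonzero and distinct.
\item[(c)] The cones at $P_n$ are $c_nC(\xi)$ and $c_n'C(\eta)$, with $c_n/c_n'\to1$ and $c_n\ne c_n'$.
\end{itemize}
\end{lemma}

\begin{proof}
By (Z), a point with sum $z_n+o(\epsilon_n)$ comes from a point of $\cZ_z$ near a representation $P$ of $\zeta$. Its coordinates are at least those of $P_n$, since $P$ is a corner. This proves the first two assertions. Pass to a subsequence along which the same points $P$ attain the minimum.

For two of them, Lemma \ref{l.laurent} shows that, along a further subsequence, the rational function
$$u\mapsto\frac{u\epsilon_{n,j}\xi}{1+\kappa_ju\epsilon_{n,j}\xi}+\frac{u\epsilon_{n,j}'\eta}{1+\kappa_j'u\epsilon_{n,j}'\eta}$$
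is the same for both. It has two distinct poles. The poles and residues determine the unordered pair $\{(\kappa_j,\epsilon_{n,j}\xi),(\kappa_j',\epsilon_{n,j}'\eta)\}$. Dividing by $\epsilon_n$ and letting $n\to\infty$, we obtain (a).

Write $\kappa,\kappa'$ for the common values of $\kappa_j,\kappa_j'$. For $x=\Phi_{x_j}(\epsilon\xi)$ we have
$$\frac1{\kappa(x)}=\frac{\epsilon(\xi^*-\xi)}{(1+\kappa\epsilon\xi)(1+\kappa\epsilon\xi^*)}.$$
Suppose that $\kappa(x)=\kappa(\tilde y)$ for infinitely many $n$. By Lemma \ref{l.laurent}, $\xi^*-\xi=\eta^*-\eta$ and $\{\kappa\xi,\kappa\xi^*\}=\{\kappa'\eta,\kappa'\eta^*\}$, where $\eta^*$ is taken in the cone from which $\tilde y$ comes. As $\kappa\xi\ne\kappa'\eta$, we get $\kappa\xi=\kappa'\eta^*$ and $\kappa\xi^*=\kappa'\eta$. So $\kappa'=-\kappa$ and $\xi^*=-\eta<0$, a contradiction. This proves (b).

Finally, $c_n=\epsilon_{n,j}(1+\kappa\epsilon_{n,j}\xi)^{-2}$, and similarly for $c_n'$. If $c_n=c_n'$ infinitely often, Lemma \ref{l.laurent} gives $\kappa\xi=\kappa'\eta$.
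\end{proof}

Two representations $(x,y)$ and $(\tilde x,\tilde y)$ are \emph{equivalent} if, after possibly exchanging $\tilde x$ and $\tilde y$, translation by $\tilde x-x$ carries the chart at $x$ to the chart at $\tilde x$, and translation by $\tilde y-y$ does the same for $y$ and $\tilde y$.

\begin{proposition}\label{p.unique}
Every open set meeting $S(\cZ)$ contains a local minimum of $S(\cZ)$ whose representations are all equivalent, and such that the two cones at each representation have different charts.
\end{proposition}

\begin{proof}
Each piece has at most one local minimum with $\kappa=0$. Avoiding a negligible set, we can therefore start from a local minimum $z$ in the open set to which Lemma \ref{l.ties} applies. The lemma gives a nearby local minimum $z'$, whose representations we order as in its statement.

Let $(x,y)$ and $(\tilde x,\tilde y)$ represent $z'$, and let $f\Gamma,\tilde f\Gamma$ be the charts at $x,\tilde x$. Put $g=\tilde f^{-1}\circ(\,\cdot+\tilde x-x)\circ f$. If $x,\tilde x$ come from $x_j,x_l$, then (a) gives $\Phi_{x_l}=\Phi_{x_j}+\tilde x-x$ and $\epsilon_{n,j}=\epsilon_{n,l}$. So $g$ conjugates a hyperbolic element of $\Gamma$ fixing $f^{-1}(x_j)$ to an element of $\Gamma$.

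If $\kappa(x)=\kappa(\tilde x)$ and $g\in PGL_2(\mathbb Q)\setminus\Gamma$, then $(C(x)\cap C(\tilde x))+C(y)$ is negligible by Lemma \ref{l.hecke}. Choose a generic $\zeta'\in S(\cZ_{z'})$ outside all such sets and their analogues for the second coordinate. A second application of Lemma \ref{l.ties} gives a local minimum $z''$.

Take two representations of $z''$, coming from $(x,y)$ and $(\tilde x,\tilde y)$. By (b) for $z'$, property (a) for $z''$ holds without exchanging coordinates. So $\kappa(x)=\kappa(\tilde x)$, the new first coordinates still differ by $\tilde x-x$, and $g$ conjugates a hyperbolic element fixing $f^{-1}(x)$ to an element of $\Gamma$. Since $x\notin\{x_j,x_j^*\}$, our two hyperbolic elements have no common fixed point. They therefore generate the algebra $M_2(\mathbb Q)$, and $g\in PGL_2(\mathbb Q)$ by the Skolem--Noether theorem. By (a) and the choice of $\zeta'$, we get $g\in\Gamma$. The same argument applies to the second coordinates, so the two representations are equivalent.

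The last assertion follows from (c). Indeed, $\Gamma$ is discrete, so the dilations carrying one given chart to another form a closed discrete set.
\end{proof}

For pieces of cones, equivalence takes a simple form.

\begin{lemma}\label{l.cone}
If translation by $c$ carries the chart of a cone to the chart of a cone, then $c=0$.
\end{lemma}

\begin{proof}
If $f\Gamma$ is the chart of a cone, then $f^{-1}(0)$ is the Galois conjugate of $f^{-1}(\infty)$. Translations fix $\infty$.
\end{proof}

\section{Sequences determined by their Markov values}\label{s.seeds}

A \emph{seed} is a sequence $A\in X$ with finitely many twos such that $\lambda_0(A)>3$ and $\lambda_0(A)>\sup_{k\ne0}\lambda_k(A)$. It is \emph{determined in} $Y\subset\Sigma$ if $A$ and $A^T$ are the only centered sequences of $Y$ with Markov value $\lambda_0(A)$. We first find seeds determined in $X$, and then seeds determined in $\Sigma$.

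\subsection{The tangent system at $z_T$}
The pairs $(-[0;A_+],-[0;A_-])$, with $A\in X$ and $a_0=2$, form a system whose smallest sum is $2-z_T$. So there are finitely many \emph{maximizers}, that is, sequences $A\in X$ with $\lambda_0(A)=z_T$, and both their halves are eventually periodic. Neither half ends in $\overline1$, since in such a half one can insert $2_2$ at a distant position of either parity. Hence the runs of ones in maximizers have bounded length. By compactness we obtain:
\begin{itemize}
\item[(R)] If $r$ is large and $\mathcal B$ is a finite set of $r$-padded blocks, then the Markov values of concatenations of words of $\mathcal B\cup\{1\}$ are at most a constant $t(\mathcal B)<z_T$.
\end{itemize}

Let $\mathcal T$ be the tangent system at $2-z_T$. For $P\in\mathcal T$, let $A_n(P)\in X$ be the sequence corresponding to $P_n$. Transposition acts on $\mathcal T$ and exchanges the coordinates.

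Suppose that $P=(\xi,\eta)$ lies over the maximizer $A$ and that $\lambda_k(A)=z_T$. Then
$$z_T-\lambda_k(A_n(P))=(c_k\xi+c_k'\eta+o(1))\,\epsilon_n,$$
where $(\xi,\eta)\mapsto(c_k\xi,c_k'\eta)$ maps the product over $A$ onto the product over the shifted maximizer. The coefficients are positive, $c_0=c_0'=1$, the $c_k$ increase strictly with $k$, and $\max\{c_k,c_k'\}\to\infty$ as $|k|\to\infty$. We call $P$ \emph{dominant} if $c_k\xi+c_k'\eta\ge\xi+\eta$ for all such $k$. This defines a closed sector, and in its interior the inequalities with $k\ne0$ are strict. Some point of $\mathcal T$ is interior to its sector: take a point with positive coordinates at which these linear forms have distinct values, and shift to the smallest one.

The sums of the points on the boundaries of the sectors, on the axes and on the diagonals form a negligible set. So we can fix an open interval $U$ and a system $\cZ$, open and compact in $\mathcal T$, such that:
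\begin{itemize}
\item $U$ meets $S(\cZ)$;
\item the points of $\cZ$ are interior to their sectors and satisfy $\xi>\eta>0$;
\item every dominant point with sum in $U$ belongs to $\cZ$, up to transposition.
\end{itemize}

Equivalent representations in $\cZ$ are equal. Indeed, by Lemma \ref{l.cone} and the condition $\xi>\eta$, they have the same coordinates and the same charts. If the cones at $-p$ and $-\tilde p$ have the same chart, some $\gamma\in\Gamma$ satisfies $\gamma p=\tilde p$ and $\gamma'(p)=1$. As $p$ is irrational, $\gamma$ is an integer translation, and so $p=\tilde p$. Thus both representations lie over the same maximizer.

\subsection{An interval of relative scales}
Let $C_1,\dots,C_l$ represent all cones up to dilation. A \emph{state} is a product $C_i\times e^tC_{i'}$, where $t$ is taken modulo the logarithm of the multiplier of $C_{i'}$. The states form a finite union of circles. A corner \emph{has} a given state if the product of its cones, with their charts, is a dilate of it. A state is \emph{symmetric} if its two factors have the same chart. There are finitely many symmetric states.

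Let $\cR$ be the closure of the set of states of stable corners of $\cZ$ with sum in $U$. By Proposition \ref{p.unique}, it contains a non-symmetric state. The persistence of stability and (Z) give:
\begin{itemize}
\item[(S)] Let $P$ be a stable point, with positive coordinates, of a state in $\cR$. Then a neighborhood of $P$ is carried onto a neighborhood in $\cZ$ by a pair of increasing M\"obius maps which respect the charts and send $P$ to a stable point with sum in $U$. The ratio of their derivatives at $P$ can be taken arbitrarily close to $1$. In particular, if $P$ is a corner, its states belong to $\cR$.
\end{itemize}

\begin{lemma}\label{l.interval}
The set $\cR$ contains an interval.
\end{lemma}

\begin{proof}
Cut the circles at the symmetric states. This gives a compact one-dimensional manifold $\Omega$ whose interior $\Omega^\circ$ is the set of non-symmetric states. We claim that every $\sigma\in\Omega$ has a compact neighborhood $V$ with translations $\pi,\pi_1,\pi_2,\ldots:V\to\Omega^\circ$ such that $\pi_n\to\pi$, $\pi_n\ne\pi$, and all of them map $\cR\cap V\cap\Omega^\circ$ into $\cR$.

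Suppose first that $\sigma\in\Omega^\circ$. By Proposition \ref{p.unique} and Lemma \ref{l.cone}, $\sigma$ has a stable corner $P$ with positive coordinates and with a non-symmetric state. The numbers $\kappa$ at $P$ are nonzero, since only the vertex of a cone is conjugate to $\infty$. In the same way, the tangent system at $P$ has a stable corner $P'$ with generic sum and with a non-symmetric state $\sigma'$. For small $|t|$, both corners remain stable when $\sigma$ is replaced by $\sigma+t$. Using (S) twice, we can take $\pi(\sigma+t)=\sigma'+t$.

By (Z), the points $P_n'$ are stable corners of $\sigma+t$ for all large $n$ and all $t$ in a fixed neighborhood of $0$. This neighborhood is independent of $n$ for two reasons. Points outside a fixed neighborhood of $P$ have sums at a definite distance from that of $P$, and inside it the rescaled system is a $C^1$-small perturbation of the tangent system. By Lemma \ref{l.ties}(c), along a subsequence $P_n'$ has the state $\sigma'+t+t_n$ with $0\ne t_n\to0$. This defines $\pi_n$.

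Now let $\sigma$ be a boundary point. Proposition \ref{p.unique} and Lemma \ref{l.cone} give a local minimum with at most two representations, $(\xi,\eta)$ and $(\eta,\xi)$, both with non-symmetric states. For small $t\neq0$ of a given sign, a fixed one of them has the smaller sum in $\sigma+t$, and is therefore a stable corner. By (S) we get a translation of a one-sided neighborhood of $\sigma$ into $\Omega^\circ$ which maps the points of $\cR\cap\Omega^\circ$ into $\cR$. Composing it with the translations already found proves the claim.

Take a finite cover of $\Omega$ by such sets $V$, with a small Lebesgue number $\rho$. Given $\delta>0$, fix for each $V$ an index $n$ with $0<|\pi_n-\pi|<\delta$. Call a finite subset of an interval of $\Omega^\circ$ a \emph{$\delta$-chain} if its consecutive points are at most $\delta$ apart. If $F\subset\cR$ is a $\delta$-chain of diameter less than $\rho$, it lies in some $V$. Then $\pi(F)\cup\pi_n(F)\subset\cR$ is a $\delta$-chain whose diameter is larger by $|\pi_n-\pi|$. Starting from a single point, we reach diameter at least $\rho$ in finitely many steps. Since $\delta$ is arbitrary and $\cR$ is closed, the lemma follows.
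\end{proof}

\subsection{Construction of seeds}

\begin{proposition}\label{p.Xseed}
For every open arc $J\subset\TT$ there are seeds determined in $X$, with phase in $J$ and Markov value arbitrarily close to $z_T$.
\end{proposition}

\begin{proof}
For a point $(f([0;u\overline1]),\tilde f([0;u'\overline1]))$ of a product of pieces, define the phase as $(fg_u)'(\omega)/(\tilde fg_{u'})'(\omega)\in\TT$. By Lemma \ref{l.interval}, $C_i\times e^tC_{i'}\in\cR$ for $t$ in some interval. Choose nonzero $\xi\in C_i$ and $\eta\in C_{i'}$ whose expansions end in $\overline1$. By inserting a sparse block far out in the expansion of $\xi$ (Lemma \ref{l.tune}), we arrange that $(\xi,e^t\eta)$ has phase in $J$ for $t$ in a subinterval.

This point is stable unless $e^t$ lies in the closure of the set of ratios $-(\xi'-\xi)/(\eta'-\eta)$, with $\xi',\eta'$ in bounded parts of the cones. These ratios form a set of dimension at most $2D<1$. Their limits as $(\xi',\eta')\to(\xi,\eta)$ lie, modulo $\nu^{\mathbb Z}$, in a translate of the null set $E(1,1)$. So the point is stable for almost every $t$. By (S), there is a stable point $P\in\cZ$ with sum in $U$ and phase in $J$, whose expansions end in $\overline1$. We show that $A_n=A_n(P)$ has the required properties for large $n$. Its phase tends to that of $P$, and $\lambda_0(A_n)=z_T-O(\epsilon_n)$.

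Suppose that $\lambda_{k_n}(A_n)\ge\lambda_0(A_n)$ for infinitely many $n$, say with $k_n>0$. By (Z), the continued fraction following position $k_n$ is within $O(\epsilon_n)$ of $[0;A_+]$ for some maximizer $A$. Now $(A_n)_+=u\overline1$ with $|g_u'|\gtrsim\epsilon_n$, while maximizers have bounded runs of ones. So this distance is $\gtrsim\min\{1,\varphi^{2k_n}\epsilon_n\}$, and $k_n$ is bounded. This contradicts the fact that $P$ is interior to its sector. Since $\lambda_k(A_n)\to\sqrt5$ as $|k|\to\infty$, the sequence $A_n$ is a seed.

Let $B_n\in X$ be centered, with the same value as $A_n$. By (Z), $B_n=A_n(Q_n)$ with $Q_n$ bounded. Every limit point of $Q_n$ is dominant and has the same sum as $P$. So $Q_n\in\cZ$ for large $n$, up to transposition. The persistence of the stability of $P$ gives $Q_n=P$.
\end{proof}

\begin{proposition}\label{p.seed}
There are seeds determined in $\Sigma$, with phase in $\mathcal J$ and Markov value arbitrarily close to $z_T$.
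\end{proposition}

\begin{proof}
Let $\ell$ be large, $r=\lfloor\sqrt\ell\rfloor$ and $\rho=\ell^{-3/(1-2D')}$. Since $\dim X=D$, there are $e^{(D-o(1))\ell}$ blocks $v$, all of the same length $O(\ell)$, with $|\tau(v)|\ge\exp(-\ell+\ell^{2/3})$. By Lemma \ref{l.tune} with $R=\lfloor\ell^{1/4}\rfloor$, each of them can be completed to two $r$-padded blocks $v^\pm=1_r\,v\,1_r\,e\,1_{r'}$ of length $O(\ell)$ with
$$\tau(v^\pm)=\exp(-\ell\pm\rho+O(\rho^2)).$$
Let $\mathcal B$ be the set of all these blocks.

Fix in advance a closed arc in $\mathcal J$. By \eqref{e.E} and Fubini's theorem, it contains a phase $s_0$ such that, for each sign, at least half of the pairs $(v^\pm,\tilde v^\mp)$ satisfy $\dist(s_0,E(v^\pm,\tilde v^\mp))>4\rho$. We call these the \emph{good pairs} of sign $\pm$, and we lift $s_0$ to $[1,\varphi^4]$.

Let $A$ be a seed determined in $X$, with phase within $\rho$ of $s_0$ and with value close to $z_T$ and greater than $t(\mathcal B)$. Write $A_+=b_0\overline1$ and $A_-=b_0'\overline1$, where $b_0,b_0'$ end with $1_r$, $s(b_0,b_0')>0$ and $|\log(s(b_0,b_0')/s_0)|\le\rho$. Consider the sequences $B$ with central digit $2$ and
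$$B_+=b_0\,1_n\,b_1b_2\dots,\qquad B_-=b_0'\,1_n\,b_1'b_2'\dots$$
Here $(b_k,b_k')$ is any good pair, of sign $+$ if the current ratio $s_k$ is at most $s_0$ and of sign $-$ otherwise. We also allow \emph{truncations}, in which both halves continue with $\overline1$ after finitely many steps. By \eqref{e.mult}, $|\log(s_k/s_0)|\le3\rho$ for all $k$. So Lemma \ref{l.sep} applies to all these sequences with $k_0=\infty$.

As $n\to\infty$, they converge uniformly to $A$. By (R) and compactness, we can fix $n$ so large that the truncations are seeds and the following holds: if a centered sequence of $X$ has value $\lambda_0(B)$ for some $B$ as above, then its halves begin with $b_0,b_0'$, up to transposition.

At each step there are $e^{(2D-o(1))\ell}$ choices, and sequences which first differ at step $k$ give points $([0;B_+],[0;B_-])$ at distance $\gtrsim e^{-(\ell+1)k}$. These points thus form a set of dimension at least $2D-o(1)$. By Lemma \ref{l.sep}, addition is bi-Lipschitz on it. By \eqref{e.other}, if $\ell$ is large then some $B$ satisfies $\lambda_0(B)\notin\lambda_0(\Sigma\setminus X)$.

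Every centered sequence of $\Sigma$ with value $\lambda_0(B)$ therefore has halves beginning with $b_0,b_0'$, up to transposition. By compactness, the same is true for all nearby values. Lemma \ref{l.sep} now shows that a truncation close enough to $B$ is determined in $\Sigma$. Its phase is within $3\rho$ of $s_0$, and so lies in $\mathcal J$.
\end{proof}

\section{Proof of Theorem \ref{t.top}}\label{s.proof}

Fix a finite prefix-free set $\mathcal B$ as in (R) with $HD(K(\mathcal B))>D-\vartheta$, for instance the blocks $v^+$ above with $\ell$ large. Let $A=\overline1\,\mathbf a\,\overline1$ be a seed given by Proposition \ref{p.seed}, with
$$\lambda_0(A)>\max\{t_0,\ t(\mathcal B),\ z_T-\vartheta\}.$$
We mark the digit of $\mathbf a$ at position $0$.

\subsection{The periodic sequence}
Starting from the phase of $A$, we choose an allowed sequence of moves by applying Lemma \ref{l.J} twice. First we choose a palindromic list $\mathbf p$ of left moves, after which the left move $\mathbf a$ is allowed and leads to a phase in $\mathcal J$. From that phase we choose a palindromic list $\mathbf q$ of right moves, after which the following right moves are allowed in turn: $\mathbf a^T$, the blocks of $\mathbf p$, $\mathbf a$, and $2_2$. Both requirements are open and dense conditions on the phase reached by the list.

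Let $r$ be a large constant, to be fixed in Lemma \ref{l.unique}. Joining the blocks of each list by runs $1_{4r+1}$, we get palindromes of odd length, still denoted by $\mathbf p$ and $\mathbf q$. For large $n$, let $W$ be the sequence of odd period $j=100n+1$ which consists of ones except for the following words in each period:
$$\begin{array}{c|cccccccc}
\text{word}&\mathbf a^T&\mathbf p&\mathbf a&\mathbf q&\mathbf a^T&\mathbf p&\mathbf a&2_2\\ \hline
\text{position}&-2n&-n&0&c&2c&2c+n&2c+2n&c'
\end{array}$$
Here $c\in\{5n,5n+1\}$ and $c'\in\{21n,21n+1\}$. The position is that of the marked digit for $\mathbf a$ and $\mathbf a^T$, of the central digit for $\mathbf p$ and $\mathbf q$, and of the first digit for $2_2$.

Put $\delta=\varphi^{-2n}$ and $m_0=\lambda_0(W)$, so that $m_0\to\lambda_0(A)$ as $n\to\infty$. Implied constants below do not depend on $n$. By \eqref{e.size}, a subword $u$ of $W$ of length $xn+O(1)$, with $x\le300$, has $|g_u'|\asymp\delta^x$.

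The reflection about $-n$ preserves $W$ until the first $2$ of $\mathbf q$, that is, on $(-7n+O(1),5n-O(1))$. So $|\lambda_{-2n}(W)-m_0|\asymp\delta^5$, and the sign changes with the parity of $c$. The reflection about $c$ preserves $W$ until $c'$, that is, on $(-11n+O(1),21n)$. So $|\lambda_{2c}(W)-m_0|\asymp\delta^{11}$, with a sign that changes with the parity of $c'$, and $\lambda_{2c+2n}(W)=\lambda_{-2n}(W)+O(\delta^9)$. We choose $c$, and then $c'$, so that
\begin{equation}\label{e.slack}
m_0-\lambda_{-2n}(W)\asymp\delta^5,\qquad m_0-\lambda_{2c}(W)\asymp\delta^{11},\qquad m_0-\lambda_{2c+2n}(W)\asymp\delta^5.
\end{equation}
At unmarked positions, the values are at most $\max\{t_0,\sup_{k\ne0}\lambda_k(A)\}+o(1)$. Hence $m(W)=m_0\in L$.

\subsection{Local uniqueness}

\begin{lemma}\label{l.unique}
If $r$ and then $n$ are large, every centered sequence $B$ with $|m(B)-m_0|<\delta^{195}$ agrees with $W$ on $[-99n,99n]$, up to transposition.
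\end{lemma}

\begin{proof}
Cut $W_+$ and $W_-$ at equal distances from the origin into words $b_k$ and $b_k'$. We take $b_0,b_0'$ of length independent of $n$, formed by the two halves of $\mathbf a$ followed by at least $r$ ones. Up to distance $\lfloor99.5n\rfloor$, we cut so that each later pair is a single $r$-padded move.

Up to distance $50n$, these are the moves chosen above. After that, $W_-$ meets the words at $c'-j,\dots,c-j$, and then $W_+$ meets those at $j-2n$ and $j-n$. These are the reversals of the same moves, in the opposite order.

By \eqref{e.mult}, the ratios $s_k$ are within $O(\varphi^{-2r})$ in $\TT$ of the phases along this sequence of moves. Since $|b_k|=|b_k'|$, the numbers $\log|s_k|$ are bounded independently of $r$ and $n$. As the moves are allowed, Lemma \ref{l.sep} applies with some fixed $\rho>0$ once $r$ is large.

For large $n$ we have $B\in\Sigma$. Since $A$ is determined in $\Sigma$, compactness shows that the halves of $B$ or of $B^T$ begin with $b_0,b_0'$. If one of them left $W$ within distance $99n$, Lemma \ref{l.sep} would give $|m(B)-m_0|\gtrsim\delta^{99}$.
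\end{proof}

\subsection{Self-replication}

\begin{lemma}\label{l.repl}
Let $n$ be large. If $B$ agrees with $W$ on $[-99n,99n]$ and $m(B)<m_0+\delta^{195}$, then $B$ agrees with $W$ on $(-\infty,0]$.
\end{lemma}

\begin{proof}
Let $(-ln,l'n)$ be the maximal interval of agreement, where $99\le l,l'\le\infty$. For $k$ in this interval,
$$\lambda_k(B)-\lambda_k(W)=(-1)^k(\sigma F_k+\sigma'F_k').$$
Here the signs $\sigma,\sigma'$ do not depend on $k$, and $F_k,F_k'\ge0$ are the effects of the left and right deviations. We have $F_k\lesssim\delta^{l+k/n}$ and $F_k'\lesssim\delta^{l'-k/n}$, and each bound is sharp up to a constant when its exponent is at most $300$.

Suppose that $\sigma=-1$ and $l<290$, so that the left deviation raises the odd positions. If $l\le100.5$, take $k=2c-j$. Then $F_k\gtrsim\delta^{10.5}$ and $F_k'\lesssim\delta^{189}$, while $m_0-\lambda_k(W)\asymp\delta^{11}$ by \eqref{e.slack}. If $l>100.5$, take $k=-j$. Then $F_k\gtrsim\delta^{190}$, $F_k'\lesssim\delta^{199}$ and $\lambda_k(W)=m_0$. In both cases $\lambda_k(B)>m_0+\delta^{195}$, which is impossible.

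The case $\sigma'=-1$, $l'<290$ is excluded in the same way. We use $k=j-2n$ if $l'\le100.5$, where $F_k'\gtrsim\delta^{2.5}$ and $m_0-\lambda_k(W)\asymp\delta^5$, and we use $k=j$ otherwise.

So every deviation at distance less than $290n$ raises position $0$. Since $\lambda_0(B)<m_0+\delta^{195}$, it follows that $l,l'\ge194$.

Now suppose $l<\infty$. As $j$ is odd, the multiples $k$ of $j$ with $(-1)^k=\sigma$ form a progression of step $2j$. Let $k_1$ be its last term with $k_1\le-ln$. If $k_1+2c>-ln$, take $k=k_1+2c$. Then $F_k\gtrsim\delta^{10}$ and $m_0-\lambda_k(W)\asymp\delta^{11}$. Otherwise take $k=k_1+2j$, which is within $2j-2c$ of the left deviation. Then $F_k\gtrsim\delta^{190}$ and $\lambda_k(W)=m_0$. In both cases $F_k'\lesssim\delta^{388-190}=\delta^{198}$. Hence $\lambda_k(B)>m_0+\delta^{195}$, a contradiction.
\end{proof}

By Lemmas \ref{l.unique} and \ref{l.repl}, a centered periodic sequence with Markov value in $(m_0-\delta^{195},m_0+\delta^{195})$ equals $W$ or $W^T$. Therefore
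\begin{equation}\label{e.isolated}
L\cap(m_0-\delta^{195},m_0+\delta^{195})=\{m_0\}.
\end{equation}

\subsection{A Cantor set in $M\setminus L$}
Let $\beta$ be an infinite concatenation of words of $\mathcal B$. Let $B$ agree with $W$ up to position $197n$ or $197n+1$, and continue with $2_2\,1_n\,\beta$. We choose the parity so that this deviation raises position $0$. Then $\lambda_0(B)-m_0\asymp\delta^{197}$.

We check that $B$ is centered. The values at positions $k>150n$ are at most $\max\{t_0,t(\mathcal B)\}+o(1)<m_0$. The values at positions $k\le150n$ differ from those of $W$ by $O(\delta^{47})$. So, by \eqref{e.slack}, only multiples of $j$ can have value at least $m_0$. The value at the odd position $j$ is lowered, and the values at negative multiples of $j$ change by $O(\delta^{297})$. Hence
$$m(B)=\lambda_0(B)\in(m_0,m_0+\delta^{195}).$$

By \eqref{e.isolated}, all these numbers belong to $M\setminus L$. As $\beta$ varies they form a M\"obius image of $K(\mathcal B)$, whose dimension exceeds $D-\vartheta$. For large $n$, this set and the isolated point $m_0$ of $L$ lie in $(z_T-\vartheta,z_T+\vartheta)$. Theorem \ref{t.top} follows. \qed

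\end{document}
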